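# Optimal equidistribution of minimal hypersurfaces in odd-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every odd-dimensional round sphere contains connected, embedded minimal hypersurfaces of arbitrarily large area whose discrepancy is the least that a hypersurface can have. They therefore equidistribute individually, at the optimal rate and down to the optimal scale. They are smooth in $S^3$, $S^5$ and $S^7$, and in higher dimensions they are smooth outside a set of codimension seven. The same discrepancy bound holds in compact Lie groups and in other homogeneous spaces. Without homogeneity, we show that every nowhere vanishing Killing field determines a limit of embedded minimal hypersurfaces. This gives individual equidistribution in every closed Sasaki–Einstein manifold.

## 1. Introduction

### 1.1. Background and overview

Every closed Riemannian manifold $M^{n+1}$ with $3\le n+1\le 7$ contains infinitely many closed, embedded minimal hypersurfaces, by work of Marques–Neves [MN17] and Song [So23]. A basic next question is how they are distributed in $M$.

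Using the Weyl law for the volume spectrum [LMN18], Irie–Marques–Neves [IMN18] showed that their union is dense if the metric is generic. Marques–Neves–Song [MNS19] strengthened this to equidistribution. For a generic metric, they found a sequence of closed, connected, embedded minimal hypersurfaces $\Sigma_j$ such that for all smooth $f$
$$\frac{\sum_{j\le q}\int_{\Sigma_j}f}{\sum_{j\le q}|\Sigma_j|}\longrightarrow\frac1V\int_M f\qquad\text{as }q\to\infty .$$
Here $|\Sigma_j|$ denotes area and $V$ is the volume of $M$.

This theorem concerns averages, it provides no rate, and it does not apply to any prescribed metric. Two questions remain, already in the most classical setting:

> *Does the round sphere contain a sequence of connected, embedded minimal hypersurfaces that equidistributes without averaging?*

> *If so, how fast can such a sequence equidistribute, and down to which scale?*

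Large area alone is not enough. Wiygul's stackings [Wi20] in $S^3$ have arbitrarily large area and stay close to a Clifford torus. Song–Zhou [SZ21] showed that scarring along stable minimal hypersurfaces is generic. Examples must also be complicated: in $S^3$, large area forces large genus [CW83].

In this paper we answer both questions for all spheres of odd dimension:

**Optimal Equidistribution.** *Every odd-dimensional round sphere contains connected minimal hypersurfaces $\Sigma$ of arbitrarily large area that equidistribute at the rate $|\Sigma|^{-1}$, and in all balls of radius $r\gg|\Sigma|^{-1}$. Neither the rate nor the scale can be improved.*

Both statements follow from a single inequality with a sharp constant. We are not aware of a published equidistribution result for embedded minimal hypersurfaces in positive Ricci curvature that provides a rate.

### 1.2. Statement of the main results

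Throughout, $M$ is a closed, connected Riemannian manifold of dimension $n+1\ge3$. Minimal hypersurfaces are compact and embedded. They are smooth if $n+1\le7$, and in general they are smooth outside a closed set of dimension at most $n-7$ (see Subsection 2.1).

We define the **discrepancy** $\mathcal D(\Sigma)$ to be the least constant $D$ such that for all Lipschitz functions $f$ on $M$
$$\bigg|\int_\Sigma f-\frac{|\Sigma|}{V}\int_M f\bigg|\le D\int_M|\nabla f|. \tag{1.1}$$
The left-hand side is not divided by $|\Sigma|$. So any sequence with bounded discrepancy and $|\Sigma_j|\to\infty$ equidistributes at the rate $|\Sigma_j|^{-1}$.

Our main result is the following.

**Theorem 1.2.** *Let $n=2k\ge2$, let $S^{n+1}\subset\mathbb C^{k+1}$ be the unit sphere and let $K(z)=iz$ be the Hopf vector field. For every integer $m\ge1$ there is a connected minimal hypersurface $\Sigma_m\subset S^{n+1}$, with unit normal $\nu$, such that:*

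(a) $\frac m\pi V\le|\Sigma_m|\le\frac m\pi V+C(n)\log(m+1)$.

(b) $\mathcal D(\Sigma_m)=\frac12$.

(c) $\int_{\Sigma_m}\big(1-|\langle\nu,K\rangle|\big)\le C(n)\log(m+1)$.

The value in Assertion (b) cannot be lowered.

**Proposition 1.3.** *Every minimal hypersurface $\Sigma\subset M$ satisfies $\mathcal D(\Sigma)\ge\frac12$.*

Let $W_1(\Sigma)$ denote the Wasserstein distance between the normalized area measure of $\Sigma$ and the normalized volume measure. It is the supremum of $\big|\frac1{|\Sigma|}\int_\Sigma f-\frac1V\int_M f\big|$ over all $1$-Lipschitz functions $f$.

**Corollary 1.4.** *The hypersurfaces from Theorem 1.2 satisfy $W_1(\Sigma_m)\le\frac{V}{2|\Sigma_m|}$. For every open geodesic ball $B$ of radius $r<\pi$ we have*
$$\bigg|\frac{|\Sigma_m\cap B|}{|\Sigma_m|}\cdot\frac{V}{\operatorname{vol}B}-1\bigg|\le\frac{(n+1)V}{2r|\Sigma_m|}.$$
*On the other hand, every smooth minimal hypersurface $\Sigma\subset S^{n+1}$ satisfies $W_1(\Sigma)\ge\frac V{4|\Sigma|}$, and the centers of the $r$-balls that meet $\Sigma$ fill a volume of at most $2r|\Sigma|$.*

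Theorem 1.2 is a special case of a result on homogeneous spaces.

**Theorem 1.5.** *Suppose that $M$ admits an effective isometric circle action that commutes with a transitive group of isometries. Let $K$ be its generator and $\ell$ the common length of its orbits. Then for every integer $m\ge1$ there is a minimal hypersurface $\Sigma_m\subset M$ with $\mathcal D(\Sigma_m)=\frac12$ and*
$$0\le|\Sigma_m|-\frac{2mV}{\ell}\le C\log(m+1),\qquad \int_{\Sigma_m}\Big(1-\frac{|\langle\nu,K\rangle|}{|K|}\Big)\le C\log(m+1),$$
*where $C$ is independent of $m$. If $\operatorname{Ric}>0$, then $\Sigma_m$ is connected.*

This applies, for example, to Berger spheres and to compact Lie groups with bi-invariant metrics. The latter have $\operatorname{Ric}>0$ if the group is semisimple.

If we allow a lower order error, then homogeneity is not needed.

**Theorem 1.6.** *Let $K$ be a nowhere vanishing Killing field on $M$, and let $\sigma$ be the probability measure proportional to $|K|^{-1}d\!\operatorname{vol}$. Then there are minimal hypersurfaces $\Sigma_j\subset M$ with $|\Sigma_j|\to\infty$, and numbers $\varepsilon_j\to0$, such that:*

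(a) *For all Lipschitz functions $f$,*
$$\bigg|\int_{\Sigma_j}f-|\Sigma_j|\int_Mf\,d\sigma\bigg|\le\frac12\int_M|\nabla f|+\varepsilon_j|\Sigma_j|\int_M|f|.$$

(b) *For every continuous function $\Phi$ on the bundle of tangent hyperplanes,*
$$\frac1{|\Sigma_j|}\int_{\Sigma_j}\Phi(x,T_x\Sigma_j)\longrightarrow\int_M\Phi\big(x,K(x)^\perp\big)\,d\sigma .$$

(c) *If $\operatorname{Ric}>0$, then each $\Sigma_j$ is connected.*

*If $K$ generates a free circle action, then we can take $\varepsilon_j=O(|\Sigma_j|^{-1}\log|\Sigma_j|)$.*

**Corollary 1.7.** *Every closed Sasaki–Einstein manifold contains a sequence of connected minimal hypersurfaces that equidistribute individually. Their tangent planes converge to the contact distribution, and the normalized limit varifold is not a superposition of smooth hypersurfaces.*

In particular, equidistribution of area does not imply equidistribution of tangent planes.

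Two points are left open. Our method needs a Killing field without zeros, so it does not cover spheres of even dimension. We also do not rule out singularities when $n+1\ge8$.

### 1.3. Outline of the proof

Consider first the sphere, and let $\gamma$ be multiplication by $e^{i\pi/m}$. We call a set $E$ *alternating* if $\gamma E$ is its complement. An example is $\{\operatorname{Re}P>0\}$, where $P$ is a non-zero homogeneous complex polynomial of degree $m$.

We take $\Sigma_m$ to be the boundary of an alternating set $E$ of least perimeter. It is the lift of a mod 2 area minimizer in a lens space; see [BO99] for this way of describing such minimizers. Every Hopf circle meets $\Sigma_m$ at least $2m$ times, so the area grows at least linearly in $m$.

The main observation is that alternating sets can be cut and pasted along any $\gamma$-invariant domain $U$. If $F$ is alternating, then inside $U$ we may replace $E$ with $F$ or with the complement of $F$. Each replacement creates a wall in $\partial U$, and the two walls cover $\partial U$ exactly once. Minimality therefore gives
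$$|\partial E\cap U|\le|\partial F\cap U|+\tfrac12|\partial U|. \tag{1.8}$$
The error does not depend on $m$, whereas both main terms typically grow like $m$.

The unitary group commutes with $\gamma$, so every unitary image of $E$ is again a minimizer. Applying (1.8) to $E$ and these images, in both directions, and averaging over the group yields (1.1) with $D=\frac12$. Cut-and-paste comparison is a familiar way of showing that a minimizer spreads its energy evenly; see Alberti–Choksi–Otto [ACO09].

On a general manifold there are not enough isometries for this. We instead apply (1.8) to the positivity set of a Gaussian random function, whose expected perimeter we bound by a Kac–Rice computation (see [AW09]). The matching lower bound comes from counting intersections with the orbits of $K$.

### 1.4. Structure of the paper

Section 2 collects the facts that we use from geometric measure theory. In Section 3 we construct the random competitors and the minimizers. Section 4 contains the comparison inequality and the resulting two-sided estimate. The results of Subsection 1.2 are proved in Section 5.

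## 2. Preliminaries

### 2.1. Terminology and basic definitions

Integrals over $M$ are taken with respect to volume, and integrals over hypersurfaces with respect to $\mathcal H^n$.

A **minimal hypersurface** is a non-empty compact set $\Sigma\subset M$ of finite area that is stationary as a multiplicity one varifold and decomposes as $\Sigma=\Sigma_{\rm reg}\sqcup\Sigma_{\rm sing}$. Here $\Sigma_{\rm reg}$ is a smooth, embedded hypersurface that is open and dense in $\Sigma$. The set $\Sigma_{\rm sing}$ has Hausdorff dimension at most $n-7$, and it is empty if $n\le6$.

Every non-negative Lipschitz function on $M$ is a limit of non-negative smooth functions, both uniformly and in $W^{1,1}$. So it suffices to prove our integral inequalities for smooth functions.

### 2.2. Sets of finite perimeter

We identify sets that differ by a null set. For a set $E$ of finite perimeter we write $\mu_E=|D\mathbf 1_E|$ and $P(E)=\mu_E(M)$. The following facts are standard [Ma12, Chapters 12 and 16].

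**Lemma 2.1.** *Let $E,F\subset M$ be sets of finite perimeter.*

(a) *Every sequence of sets of bounded perimeter subconverges in $L^1$. For continuous $f\ge0$, the functional $w\mapsto\int f\,d|Dw|$ is lower semi-continuous under $L^1$-convergence.*

(b) $P(E\cap F)+P(E\cup F)\le P(E)+P(F)$.

(c) *Let $U$ be open with smooth boundary, and suppose that $\mu_E(\partial U)=\mu_F(\partial U)=0$. Then $\mathbf 1_E,\mathbf 1_F$ have $\{0,1\}$-valued traces on $\partial U$, and*
$$P\big((F\cap U)\cup(E\setminus U)\big)=\mu_F(U)+\mu_E(M\setminus U)+\int_{\partial U}|\mathbf 1_E-\mathbf 1_F|.$$

We call $E$ **locally minimizing** if every point has a neighborhood $B$ such that $P(E)\le P(F)$ whenever $E\triangle F\Subset B$. We recall the regularity theory for such sets [Fe70], [Si83, §§36–37].

**Theorem 2.2.** *Let $E$ be locally minimizing, with $\mu_E\ne0$. Then $\Sigma=\operatorname{supp}\mu_E$ is a minimal hypersurface and $\mu_E=\mathcal H^n\lfloor\Sigma$. A point of $\Sigma$ is regular if one of its tangent cones lies in a half-space.*

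The next lemma is Frankel's theorem [Fr66] in this setting.

**Lemma 2.3.** *If $\operatorname{Ric}>0$, then the hypersurface $\Sigma$ in Theorem 2.2 is connected.*

*Proof.* Suppose that $\Sigma$ is the disjoint union of two non-empty compact sets, and let $c$ be a shortest unit speed geodesic between them. For small $r$, the open ball $B(c(r),r)$ is disjoint from $\Sigma$. So the tangent cones at $c(0)$ lie in a half-space, and $c(0)$ is regular. The same is true for the other endpoint.

Sum the second variation of length over a parallel orthonormal frame normal to $c$. The boundary terms are mean curvatures, so they vanish. The sum equals $-\int_c\operatorname{Ric}(c',c')<0$, which contradicts the choice of $c$. ∎

## 3. Alternating sets

In this section and the next, $K$ is a nowhere vanishing Killing field whose flow $\phi_t$ satisfies $\phi_{2\pi}=\mathrm{id}$. The isotropy groups of this action of $\mathbb R/2\pi\mathbb Z$ are finite. By the slice theorem and compactness, only finitely many of them occur. Let $L$ be the least common multiple of their orders, so $L=1$ if the action is free.

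For $m\in L\mathbb N$ we set
$$\gamma:=\phi_{\pi/m},$$
and we denote by $\Gamma\subset\mathbb R/2\pi\mathbb Z$ the corresponding cyclic group of order $2m$.

No odd power of $\gamma$ has a fixed point. Indeed, suppose that $\gamma^jx=x$ and that the isotropy group of $x$ has order $p$. Then $j$ is a multiple of $2m/p$, which is even since $p$ divides $m$.

**Definition 3.1.** A set $E\subset M$ of finite perimeter is **alternating** if $\gamma E=M\setminus E$. We call it a **minimizer** if it has least perimeter among all alternating sets.

If $E$ is alternating, then so is $M\setminus E$, and the measure $\mu_E=\mu_{M\setminus E}$ is $\Gamma$-invariant.

### 3.1. Random competitors

The following lemma produces alternating sets whose expected perimeter density is asymptotically $m/(\pi|K|)$.

**Lemma 3.2.** *There are numbers $\Psi_m\ge0$, for $m\in L\mathbb N$, with $\Psi_m/m\to0$ and the following property. For each $m$ there is a random set $F$, which is almost surely alternating, such that for all continuous $f\ge0$*
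$$\mathbb E\int f\,d\mu_F\le\int_Mf\Big(\frac m{\pi|K|}+\Psi_m\Big).$$
*If the action is free, then we can take $\Psi_m=C\log(m+1)$, where $C$ is independent of $m$.*

*Proof.* Set $\theta:=\langle K,\cdot\rangle/|K|^2$, so that $|\theta|=|K|^{-1}$. Fix $\varepsilon>0$.

On the orbit of a point $x$, the formula $e(\phi_tx):=e^{iLt}$ is well defined by the choice of $L$. Extend $e$ to a thin tubular neighborhood of the orbit by composing it with the nearest point projection. This projection is equivariant, so $e\circ\phi_t=e^{iLt}e$. The real one-form $de/(iLe)$ agrees with $\theta$ along the orbit. It is therefore $\varepsilon$-close to $\theta$ on a smaller tube.

By compactness, we obtain a finite cover by invariant open sets $U_\alpha$ and smooth functions $e_\alpha:U_\alpha\to S^1$ with
$$e_\alpha\circ\phi_t=e^{iLt}e_\alpha,\qquad de_\alpha=iLe_\alpha\theta_\alpha,\qquad|\theta_\alpha-\theta|\le\varepsilon .$$
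Choose smooth invariant functions $\chi_\alpha$, supported in $U_\alpha$, with $\sum\chi_\alpha^2=1$. Set $\Lambda^2:=\sup\sum|\nabla\chi_\alpha|^2$. These choices do not depend on $m$.

Let $a_\alpha,b_\alpha$ be independent standard Gaussian variables, and define
$$\psi_\alpha:=\chi_\alpha e_\alpha^{m/L},\qquad u:=\sum_\alpha\big(a_\alpha\operatorname{Re}\psi_\alpha+b_\alpha\operatorname{Im}\psi_\alpha\big),\qquad F:=\{u>0\}.$$
Then $u\circ\gamma=-u$. Since $\sum|\psi_\alpha|^2=1$, each $u(x)$ is a standard Gaussian. So $\{u=0\}$ is almost surely a null set, and in that case $\gamma F=M\setminus F$.

**Claim 3.3.** *For continuous $f\ge0$ we have $\mathbb E\int f\,d\mu_F\le\frac1{\sqrt{2\pi}}\int_Mf\,\mathbb E|du|$.*

*Proof.* Differentiating $\mathbb Eu^2=1$ gives $\mathbb E[u\,du]=0$. So the jointly Gaussian variables $u(x)$ and $du(x)$ are independent. The functions
$$w_\delta:=\min\big\{1,\max\{0,\tfrac12+\tfrac u{2\delta}\}\big\}$$
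almost surely converge to $\mathbf 1_F$ in $L^1$ as $\delta\to0$. By independence,
$$\mathbb E|dw_\delta|=\frac{\mathbb P(|u|<\delta)}{2\delta}\,\mathbb E|du|\le\frac1{\sqrt{2\pi}}\,\mathbb E|du|.$$
The claim follows from Lemma 2.1(a) and Fatou's lemma. ∎

Taking $f=1$ shows that $F$ almost surely has finite perimeter, so it is alternating.

It remains to estimate $\mathbb E|du|$. We have $d\psi_\alpha=im\psi_\alpha\theta+\omega_\alpha$, where
$$\omega_\alpha=e_\alpha^{m/L}\big(d\chi_\alpha+im\chi_\alpha(\theta_\alpha-\theta)\big),\qquad\omega_\alpha(K)=0 .$$
Hence $du=mv\,\theta+\beta$, where
$$v:=\sum_\alpha(-a_\alpha\operatorname{Im}\psi_\alpha+b_\alpha\operatorname{Re}\psi_\alpha),\qquad\beta:=\sum_\alpha(a_\alpha\operatorname{Re}\omega_\alpha+b_\alpha\operatorname{Im}\omega_\alpha).$$
At each point $v$ is a standard Gaussian, $\beta(K)=0$, and
$$\mathbb E|\beta|^2=\sum_\alpha|\omega_\alpha|^2\le\Lambda^2+m^2\varepsilon^2. \tag{3.4}$$
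It follows that
$$\mathbb E|du|\le\sqrt{\tfrac2\pi}\,\frac m{|K|}+\Lambda+m\varepsilon. \tag{3.5}$$
Now choose $\varepsilon=\varepsilon(m)\to0$ so slowly that $\Lambda/m\to0$. Then Claim 3.3 and (3.5) prove the lemma with $\Psi_m=\Lambda+m\varepsilon$.

Finally, suppose that the action is free. Then the orbit space is a closed Riemannian manifold. Take $\delta=\delta_0m^{-1/2}$ for a small fixed $\delta_0>0$, and choose a maximal $\delta$-separated set of orbits. Let $U_\alpha$ be their $2\delta$-tubes, which have uniformly bounded overlap.

By compactness, the construction above gives $|\theta_\alpha-\theta|\le C\delta$. With standard cutoff functions we also get $\Lambda\le C\delta^{-1}$. So (3.4) becomes $\mathbb E|\beta|^2\le S^2$, where $S:=C\sqrt m$.

Fix a point and set $A:=m/|K|$. Write $\beta=v\beta_0+\beta'$, where $\beta_0$ is deterministic and $\beta'$ is centered and independent of $v$. Then $\beta_0$ is orthogonal to $\theta$, and $|\beta_0|^2+\mathbb E|\beta'|^2\le S^2$. We condition on $v$ and use Jensen's inequality, followed by $\sqrt{p^2+q^2}\le p+\min\{q,q^2/p\}$:
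$$\mathbb E|du|\le\mathbb E\sqrt{(A^2+S^2)v^2+S^2}\le\sqrt{\tfrac2\pi}\Big(A+\frac{S^2}A\Big)+\mathbb E\min\Big\{S,\frac{S^2}{A|v|}\Big\}.$$
For large $m$ we have $S\le A$ everywhere. Since $|v|$ has density at most $1$, the last term is then at most $\frac{S^2}A\big(2+\log\frac AS\big)$. As $S^2/A\le C$ and $A/S\le C\sqrt m$, we obtain
$$\mathbb E|du|\le\sqrt{\tfrac2\pi}\,\frac m{|K|}+C\log(m+1).$$
After increasing $C$, the finitely many remaining values of $m$ are covered by (3.5). Claim 3.3 now gives the last statement. ∎

### 3.2. Existence and regularity of minimizers

Even powers of $\gamma$ may have fixed points. Near such points we use the fact that an intersection of minimizers is again a minimizer, as in [CL01].

**Lemma 3.6.** *For every $m\in L\mathbb N$ there is a minimizer. Every minimizer $E$ is locally minimizing, and $\Sigma=\operatorname{supp}\mu_E$ is a $\Gamma$-invariant minimal hypersurface that meets every orbit of $K$.*

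*Proof.* Alternating sets exist by Lemma 3.2, and the condition $\gamma E=M\setminus E$ is closed under $L^1$-convergence. So a minimizer exists by Lemma 2.1(a).

Let $E$ be a minimizer, fix $x\in M$, and let $H\subset\Gamma$ be the stabilizer of $x$. The group $H$ consists of even powers of $\gamma$, so it preserves $E$. Choose $r>0$ so small that the balls $B(\gamma^jx,2r)$ are pairwise equal or disjoint, and set $B:=B(x,r)$.

Let $F$ have least perimeter among all sets that agree with $E$ outside $B$. Each $hF$, for $h\in H$, solves the same problem. By Lemma 2.1(b), so does the $H$-invariant set $F^*:=\bigcap_{h\in H}hF$.

Define $E^*$ as follows. In $\gamma^jB$ it equals $\gamma^jF^*$ if $j$ is even, and $M\setminus\gamma^jF^*$ if $j$ is odd. Outside these balls it equals $E$. This is well defined, because $F^*$ is $H$-invariant and $H$ consists of even powers. The set $E^*$ is alternating, so
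$$0\le P(E^*)-P(E)=[\Gamma:H]\big(P(F^*)-P(E)\big).$$
Hence $P(E)\le P(F^*)=P(F)$, which shows that $E$ is locally minimizing.

Since $E$ has volume $V/2$, we have $\mu_E\neq0$, and Theorem 2.2 applies. The function $\mathbf 1_E$ is locally constant on $M\setminus\Sigma$. So $M\setminus\Sigma$ is the disjoint union of two open sets, which are exchanged by $\gamma$. Every orbit is connected and $\gamma$-invariant, so it must meet $\Sigma$. ∎

## 4. The main argument

### 4.1. The comparison inequality

We now prove the integrated form of (1.8).

**Proposition 4.1.** *Let $E$ be a minimizer and let $F$ be alternating. Then for all Lipschitz functions $f\ge0$*
$$\int f\,d\mu_E\le\int f\,d\mu_F+\frac12\int_M|\nabla f|.$$

*Proof.* We may assume that $f$ is smooth. The measures $\mu_E,\mu_F$ are $\Gamma$-invariant, and averaging $f$ over $\Gamma$ does not increase $\int_M|\nabla f|$. So we may also assume that $f$ is $\Gamma$-invariant.

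Almost every $s>0$ is a regular value of $f$ for which $\{f=s\}$ has measure zero under both $\mu_E$ and $\mu_F$. Fix such an $s$, and set $U:=\{f>s\}$. Since $U$ is $\Gamma$-invariant, the sets
$$(F\cap U)\cup(E\setminus U)\qquad\text{and}\qquad(U\setminus F)\cup(E\setminus U)$$
are both alternating. The minimality of $E$ and Lemma 2.1(c) give
$$\mu_E(U)\le\mu_F(U)+\int_{\partial U}|\mathbf 1_E-\mathbf 1_F|,\qquad\mu_E(U)\le\mu_F(U)+\int_{\partial U}|\mathbf 1_E-\mathbf 1_{M\setminus F}|.$$
The two integrands add up to $1$. Averaging the two inequalities, we find
$$\mu_E(\{f>s\})\le\mu_F(\{f>s\})+\tfrac12\mathcal H^n(\{f=s\}).$$
The proposition follows by integrating over $s\in(0,\infty)$ and using the coarea formula. ∎

### 4.2. A lower bound along the orbits

**Lemma 4.2.** *Let $E$ be a minimizer and $\Sigma=\operatorname{supp}\mu_E$. Then for all Lipschitz functions $f\ge0$*
$$\int_\Sigma f\,\frac{|\langle\nu,K\rangle|}{|K|}\ge\frac m\pi\int_M\frac f{|K|}-\frac12\int_M|\nabla f|.$$

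*Proof.* Assume that $f$ is smooth and set $w:=f/|K|$. The map
$$\Sigma_{\rm reg}\times\mathbb R/2\pi\mathbb Z\longrightarrow M,\qquad(y,t)\longmapsto\phi_{-t}(y)$$
has Jacobian $|\langle\nu,K\rangle|(y)$. So by the area formula
$$2\pi\int_\Sigma w\,|\langle\nu,K\rangle|=\int_M\sum_{t\in T_x}w(\phi_tx)\,dx,\qquad T_x:=\{t\in\mathbb R/2\pi\mathbb Z:\phi_tx\in\Sigma_{\rm reg}\}. \tag{4.3}$$

The orbits through $\Sigma_{\rm sing}$ form a null set. So by Lemma 3.6, the set $T_x$ is non-empty for almost every $x$. It is also invariant under translation by $\pi/m$. Hence it contains $2m$ equally spaced points $t_1,\dots,t_{2m}$.

If $h$ is a $C^1$-function on an interval $J$ with midpoint $t_*$, then
$$\bigg|h(t_*)-\frac1{|J|}\int_Jh\bigg|\le\frac12\int_J|h'|.$$
We apply this to $h(t)=w(\phi_tx)$, on the intervals of length $\pi/m$ centered at the points $t_j$. Since $|K|$ is constant along orbits, we have $|h'(t)|\le|\nabla f|(\phi_tx)$. As $w\ge0$, we obtain
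$$\sum_{t\in T_x}w(\phi_tx)\ge\frac m\pi\int_0^{2\pi}w(\phi_tx)\,dt-\frac12\int_0^{2\pi}|\nabla f|(\phi_tx)\,dt .$$
Integrating over $x$ and using (4.3) finishes the proof, because each $\phi_t$ preserves volume. ∎

### 4.3. The key estimate

We now combine the upper and the lower bound. Set $I:=\int_M|K|^{-1}$, and let $\Psi_m$ be as in Lemma 3.2.

**Proposition 4.4.** *Let $E$ be a minimizer and $\Sigma=\operatorname{supp}\mu_E$. Then:*

(a) $0\le|\Sigma|-\frac m\pi I\le V\Psi_m$.

(b) $\int_\Sigma\big(1-|\langle\nu,K\rangle|/|K|\big)\le V\Psi_m$.

(c) *For all Lipschitz functions $f$,*
$$\bigg|\int_\Sigma f-\frac m\pi\int_M\frac f{|K|}\bigg|\le\frac12\int_M|\nabla f|+\Psi_m\int_M|f|.$$

*Proof.* Let $f\ge0$. Apply Proposition 4.1 to the random set from Lemma 3.2 and take expectations. Together with Lemma 4.2, this gives
$$\frac m\pi\int_M\frac f{|K|}-\frac12\int_M|\nabla f|\le\int_\Sigma f\,\frac{|\langle\nu,K\rangle|}{|K|}\le\int_\Sigma f\le\frac m\pi\int_M\frac f{|K|}+\Psi_m\int_Mf+\frac12\int_M|\nabla f|.$$
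Assertions (a) and (b) follow by taking $f=1$. For Assertion (c), apply these inequalities to the positive and negative parts of $f$. ∎

## 5. Proofs of the main theorems

*Proof of Proposition 1.3.* Choose Fermi coordinates $(y,t)$ on a neighborhood of a regular point, in which $\Sigma=\{t=0\}$. Let $\chi(y)\ge0$ be a non-zero smooth function with compact support, and set
$$f_\delta:=\chi(y)\max\{0,1-|t|/\delta\}.$$
Then $\int_\Sigma f_\delta=\int_\Sigma\chi$. As $\delta\to0$, we have $\int_Mf_\delta\to0$ and $\int_M|\nabla f_\delta|\to2\int_\Sigma\chi$. So (1.1) forces $D\ge\frac12$. ∎

*Proof of Theorem 1.5.* Normalize the circle action to have period $2\pi$. Let $G$ be the closure of the given transitive group in the isometry group of $M$. Then $G$ is compact and commutes with each $\phi_t$.

If some $\phi_t$ fixes a point, then it fixes the $G$-orbit of this point, which is all of $M$. So the action is free. Moreover $|K|\equiv\ell/2\pi$, and hence $\frac m\pi I=2mV/\ell$.

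For $m\ge1$, let $E$ be a minimizer and set $\Sigma_m:=\operatorname{supp}\mu_E$. The bounds on the area and on the normal follow from Proposition 4.4(a), (b), with $\Psi_m=C\log(m+1)$. Connectedness in the case $\operatorname{Ric}>0$ follows from Lemmas 3.6 and 2.3.

It remains to bound the discrepancy. Each $g\in G$ commutes with $\gamma$, so $gE$ is also a minimizer. Applying Proposition 4.1 to the pairs $(E,gE)$ and $(gE,E)$ gives, for Lipschitz $f\ge0$,
$$\bigg|\int_{\Sigma_m}f-\int_{\Sigma_m}f\circ g\bigg|\le\frac12\int_M|\nabla f|. \tag{5.1}$$
Since $G$ acts transitively, its Haar probability measure satisfies $\int_Gf(gx)\,dg=\frac1V\int_Mf$ for every $x$. So averaging (5.1) over $G$ yields (1.1) with $D=\frac12$ for all $f\ge0$.

Adding a constant to $f$ changes neither side of (1.1), so the sign condition can be dropped. With Proposition 1.3, we conclude that $\mathcal D(\Sigma_m)=\frac12$. ∎

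*Proof of Theorem 1.2.* Apply Theorem 1.5 to the Hopf action. It commutes with the transitive group $U(k+1)$, and its orbits have length $2\pi$. ∎

*Proof of Corollary 1.4.* The upper bound on $W_1(\Sigma_m)$ follows from (1.1), because $\int|\nabla f|\le V$ if $f$ is $1$-Lipschitz.

Next, apply (1.1) to $f=\min\{1,\delta^{-1}\operatorname{dist}(\cdot,S^{n+1}\setminus B)\}$ and let $\delta\to0$. This gives
$$\Big||\Sigma_m\cap B|-\frac{|\Sigma_m|}V\operatorname{vol}B\Big|\le\frac12|\partial B|.$$
Since $\sin t/t$ is decreasing on $(0,\pi)$, we have $|\partial B|\le\frac{n+1}r\operatorname{vol}B$. This proves the estimate for balls.

Now let $\Sigma$ be any smooth minimal hypersurface of the sphere, with principal curvatures $\kappa_i$. Before the first focal point, its normal exponential map has Jacobian $\prod_i(\cos t-\kappa_i\sin t)$. This is at most $\cos^nt\le1$, by the inequality of arithmetic and geometric means (see also [HK78]). So the $r$-neighborhood of $\Sigma$ has volume at most $2r|\Sigma|$, which is the last statement.

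Finally, testing with $f=\operatorname{dist}(\cdot,\Sigma)$ gives
$$W_1(\Sigma)\ge\frac1V\int_0^{V/(2|\Sigma|)}\big(V-2r|\Sigma|\big)\,dr=\frac V{4|\Sigma|}.\qquad∎$$

*Proof of Theorem 1.6.* Suppose first that the flow of $K$ is periodic. Rescaling $K$ changes neither $\sigma$ nor $K^\perp$, so we may assume that $\phi_{2\pi}=\mathrm{id}$. For $m\in L\mathbb N$, let $\Sigma_m$ be the boundary of a minimizer.

By Proposition 4.4(a), we have $|\Sigma_m|\ge\frac m\pi I$ and
$$\bigg||\Sigma_m|\int_Mf\,d\sigma-\frac m\pi\int_M\frac f{|K|}\bigg|\le\frac{V\Psi_m}{I\min|K|}\int_M|f|.$$
Combined with Proposition 4.4(c), this proves Assertion (a) with $\varepsilon_m=C\Psi_m/m\to0$. If the action is free, then $\Psi_m=C\log(m+1)$, which gives the stated rate.

By Assertion (a), the normalized area measures converge weakly to $\sigma$. By Proposition 4.4(b),
$$\frac1{|\Sigma_m|}\int_{\Sigma_m}\Big(1-\frac{|\langle\nu,K\rangle|}{|K|}\Big)\longrightarrow0. \tag{5.2}$$
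Since $\Phi$ is uniformly continuous, these two facts imply Assertion (b). Assertion (c) follows from Lemmas 3.6 and 2.3.

For general $K$, the closure of its flow in the isometry group of $M$ is a torus. The elements that generate circles are dense in the Lie algebra of this torus. So there are nowhere vanishing Killing fields $K_j$ with periodic flows such that $K_j\to K$ uniformly.

Apply the periodic case to $K_j$, and choose a hypersurface $\Sigma_j$ of area at least $j$ for which both $\varepsilon_m$ and the quantity in (5.2) are at most $1/j$. The densities of the measures $\sigma_j$ associated with $K_j$ converge uniformly to the density of $\sigma$. So Assertion (a) holds for $\sigma$, with a different sequence $\varepsilon_j\to0$. Since $K_j/|K_j|\to K/|K|$ uniformly, (5.2) also holds for $K$ along the sequence $\Sigma_j$. Assertions (b) and (c) follow as before. ∎

*Proof of Corollary 1.7.* A Sasaki–Einstein manifold has $\operatorname{Ric}>0$, and its Reeb field $K$ is a Killing field of unit length. So $\sigma$ is the normalized volume measure. Theorem 1.6 gives the required sequence, and $K^\perp$ is the kernel of the contact form $\eta$.

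Suppose that the limit varifold were an average of varifolds of smooth hypersurfaces. The non-negative function $1-|\langle\nu,K\rangle|$ has integral zero against the limit. So almost every hypersurface in the average would be everywhere tangent to $\ker\eta$. On such a hypersurface $\eta$ pulls back to zero, and hence so does $d\eta$. This contradicts the non-degeneracy of $d\eta$ on $\ker\eta$. ∎
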